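\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Weyl's Law for Quasinormal Modes]{Weyl's Law for Quasinormal Modes of Schwarzschild and Schwarzschild--de Sitter Black Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of quasinormal modes of modulus at most $R$ is asymptotic to $cR^3$, with $c>0$, for the Schwarzschild black hole and for all subextremal Schwarzschild--de Sitter and Reissner--Nordstr\"om--de Sitter black holes. The modes and their reflections are the zeros of a function built from the holonomy of the radial equation. We determine the exponential growth rate of this function at almost every complex frequency, which gives the limiting distribution of the modes and a formula for~$c$.
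\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study waves on the exterior of a black hole with metric
\[
-f\,dt^2+f^{-1}dr^2+r^2g_{S^2},\qquad f(r)=1-\frac{2M}{r}+\frac{Q^2}{r^2}-\frac{\Lambda r^2}{3},\qquad M>0,
\]
in the following two cases.
\begin{itemize}
\item[(S)] $\Lambda=Q=0$. This is the Schwarzschild black hole.
\item[(dS)] $\Lambda>0$, and $f$ has two simple positive zeros if $Q=0$, or three if $Q\neq0$. These are the subextremal Schwarzschild--de Sitter and Reissner--Nordstr\"om--de Sitter black holes.
\end{itemize}
The field is a massless scalar. If $Q=0$, it may also be an electromagnetic or gravitational perturbation, described by the Regge--Wheeler equation of spin $s=1$ or $s=2$.

A \emph{quasinormal mode} is a frequency $\sigma$ for which there is an outgoing solution with time dependence $e^{-i\sigma t}$; see Section~\ref{sec:ends}. In case~(S) the modes are taken in the plane cut along $-i[0,\infty)$. Let $\mathcal Q_\ell$ be the multiset of modes of angular momentum $\ell$, and set
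\[
n_\ell(R)=\#\{\sigma\in\mathcal Q_\ell: 1<|\sigma|\le R\},\qquad N(R)=\sum_\ell(2\ell+1)\,n_\ell(R).
\]
The lower cutoff $1$ may be replaced by any positive number.

\medskip

The first theorem is a Weyl law for this counting function.

\begin{theorem}\label{thm:weyl}
In both cases there is a constant $c=c(M,Q,\Lambda)\in(0,\infty)$, the same for all the fields above, such that
\[
N(R)=cR^3+o(R^3)\qquad\text{as }R\to\infty .
\]
\end{theorem}

The second theorem describes where the modes lie and identifies $c$. We write $L=\sqrt{\ell(\ell+1)}$.

\begin{theorem}\label{thm:measure}
As $\ell\to\infty$, the measures
\[
\mu_\ell=\frac1L\sum_{\sigma\in\mathcal Q_\ell}\delta_{\sigma/L}
\]
converge vaguely on $\C$ to a measure $\mu$ that vanishes near $0$, and
\[
c=\frac23\int_\C|z|^{-3}\,d\mu(z).
\]
The measure $\mu$ is obtained from the Laplacian of a subharmonic function, given in \eqref{eq:UdS} and \eqref{eq:US} by lengths of curves for an explicit quadratic differential.
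\end{theorem}

We do not estimate the remainder, and we do not treat rotating black holes.

\subsection*{Prior Results}
Bachelot--Motet-Bachelot \cite{BMB} and S\'a Barreto--Zworski \cite{SZ} defined the modes as scattering resonances, and \cite{SZ} describes them in strips below the real axis. Vasy \cite{Va} characterized them for $\Lambda>0$ by regularity at the horizons.

A Weyl law was conjectured by Jaramillo, Macedo, Meneses-Rojas, Raffaelli and Al~Sheikh \cite{JMMRS}. J\'ez\'equel \cite{Je} proved the upper bound $O(R^3)$ for Schwarzschild--de Sitter black holes. Hitrik and Zworski \cite{HZ} proved a lower bound of order $R^3$ for Schwarzschild and Schwarzschild--de Sitter black holes by describing the modes in a narrow sector. These are the strongest earlier results known to us, and for $\Lambda=0$ we know of no earlier upper bound in the whole cut disc. Theorem~\ref{thm:weyl} establishes the power law conjectured in \cite{JMMRS} for the black holes above. We do not compare $c$ with the closed forms proposed there.

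Weyl laws for the resonances of balls and radial potentials, also obtained by summing over angular momenta, are due to Zworski \cite{Zw} and Stefanov \cite{St}.

\subsection*{Structure}
Our argument resembles in outline the method by which Doll, Fedosova and Pohl \cite{DFP}, following Guillop\'e and Zworski \cite{GZ}, count resonances on hyperbolic surfaces with a twist. They diagonalize the twisting representation in each end, reach the unphysical half-plane by a reflection formula, cancel the poles of the model ends, and count the zeros of the resulting entire function.

Here the twist is the holonomy of the complexified radial equation, a non-unitary representation of a free group. Diagonalizing it at a horizon produces the outgoing and incoming solutions. Multiplying the outgoing Wronskian by its reflection under $\sigma\mapsto-\sigma$ then gives, for $\Lambda>0$, a trace of the twist minus an explicit term.

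An asymptotic formula needs the exact growth rate of this function, and the two terms may cancel. We avoid the cancellation by passing to high powers of the two local holonomies. An exact identity returns us to the original function.

Two ingredients come from earlier work. Monodromy was applied to highly damped modes at fixed $\ell$ by Motl--Neitzke \cite{MN} and Cardoso--Nat\'ario--Schiappa \cite{CNS}, and expressions for scattering coefficients in terms of monodromy appear in \cite{CLMR,NC}. The principle that traces grow according to the foliation of a generic quadratic differential is that of Gaiotto--Moore--Neitzke \cite{GMN}. We prove the version we need.

\subsection*{Outline}
Section~\ref{sec:prelim} contains two facts from function theory. In Section~\ref{sec:radial} we define the modes and the twist and prove the reflection formula. Section~\ref{sec:growth} determines the growth of traces. In Section~\ref{sec:count} we treat the cases (dS) and (S) in turn and then prove both theorems.

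\section{Preliminaries}\label{sec:prelim}

\subsection*{Conventions}
Constants $C$ may depend on the black hole and the field, but not on $\sigma$ or $L$. Zeros are counted with multiplicity. Paths are piecewise $C^1$. Vague convergence is convergence against continuous functions of compact support.

\subsection*{Zeros of Holomorphic Functions}
Let $\Omega\subset\C$ be open and connected, $K\subset\Omega$ compact and $z_0\in\Omega$. By Jensen's formula, a holomorphic function $g$ on $\Omega$ has at most
\begin{equation}\label{eq:jensen}
C(\Omega,K,z_0)\log\bigl(\sup\nolimits_\Omega|g|/|g(z_0)|\bigr)
\end{equation}
zeros in $K$.

\begin{lemma}\label{lem:sub}
Let $g_L$ be holomorphic on $\Omega$. Suppose that the functions $v_L=L^{-1}\log|g_L|$ are locally uniformly bounded above and converge almost everywhere to a finite limit as $L\to\infty$. Then this limit has a subharmonic representative $U$, we have $\limsup v_L\le U$ everywhere, and
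\[
\frac1L\sum_{g_L(z)=0}\delta_z\longrightarrow\frac1{2\pi}\Delta U\qquad\text{vaguely on }\Omega .
\]
\end{lemma}

\begin{proof}
By \cite[Theorem~4.1.9]{Ho}, every subsequence has a further subsequence that either tends to $-\infty$ locally uniformly, or converges in $L^1_{\rm loc}$ to a subharmonic function dominating its upper limit. The hypothesis excludes the first alternative and identifies the limit in the second. So $v_L\to U$ in $L^1_{\rm loc}$. The positive measures $\Delta v_L$ then converge as distributions, and hence vaguely.
\end{proof}

\section{The Radial Equation and its Holonomy}\label{sec:radial}

\subsection{The Radial Equation}
Let $r_*$ be the tortoise coordinate, $dr_*=dr/f$. Put
\[
x=\frac1r,\qquad V(x)=\frac f{r^2}=x^2-2Mx^3+Q^2x^4-\frac\Lambda3,\qquad D=V\partial_x=-\partial_{r_*}.
\]
Separation of variables leads to
\begin{equation}\label{eq:ode}
D^2u=\bigl((L^2+p)V-\sigma^2\bigr)u .
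\end{equation}
For the scalar field $e^{-i\sigma t}r^{-1}u\,Y_{\ell m}$ we have
\[
p=rf'=2Mx-2Q^2x^2-\frac{2\Lambda}{3x^2}.
\]
For spin $s=1,2$ we have $p=2M(1-s^2)x$ and $\ell\ge s$. The Wronskian $W(u,v)=uDv-vDu$ of two solutions is constant.

The exterior region is an interval $(x_-,x_+)$ on which $V>0$. The point $x_+$ is the event horizon. In case (dS), $x_-$ is the cosmological horizon and all zeros of $V$ are simple. In case (S), $x_-=0$. At a horizon the surface gravity is $\kappa_\pm=\mp V'(x_\pm)/2>0$.

\begin{lemma}\label{lem:sing}
In case \emph{(dS)} all solutions of \eqref{eq:ode} are meromorphic at $x=0$. If $Q\ne0$, they are meromorphic at $x=\infty$. If $Q=0$, the monodromy around $x=\infty$ is unipotent.
\end{lemma}

\begin{proof}
For $s=1,2$ the point $x=0$ is an ordinary point. For the scalar field, $y=xu$ solves
\[
y''+\Bigl(\frac{V'}V-\frac2x\Bigr)y'+\Bigl(\frac{\sigma^2}{V^2}-\frac{L^2}V\Bigr)y=0,
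\]
which has exponents $0$ and $3$ at $x=0$. Since $V'(0)=0$, the Frobenius series $1+a_2x^2+\cdots$ meets no obstruction at order $x^3$. So all solutions $y$ are holomorphic at $0$.

In the variable $r$ the same equation reads
\[
(r^2fy')'+(\sigma^2r^2/f-L^2)y=0,
\]
and $r=0$ is an ordinary point if $Q\neq0$. If $Q=0$, then $r=0$ is a regular singular point of \eqref{eq:ode} with the integer exponents $1\pm s$, where $s=0$ for the scalar field.\end{proof}

\subsection{The Ends}\label{sec:ends}
At a horizon $x_j$, where $j\in\{+,-\}$, the exponents of \eqref{eq:ode} are $\pm\nu_j$ with $\nu_j=-i\sigma/(2\kappa_j)$. The outgoing solution on $(x_-,x_+)$ is
\begin{equation}\label{eq:frob}
u_j(\sigma)=\frac{|x-x_j|^{\nu_j}}{\Gamma(1+2\nu_j)}\Bigl(1+\sum_{n\ge1}a_n(x-x_j)^n\Bigr).
\end{equation}
The denominator of $a_n$ is $\prod_{m\le n}m(m+2\nu_j)$, so the Gamma factor makes $u_j$ entire in $\sigma$. We put $\tilde u_j(\sigma)=u_j(-\sigma)$.

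In case (S) we let $u_-(\sigma)$ be the Jost solution. It satisfies
\[
u_-\sim e^{i\sigma r_*},\qquad Du_-\sim-i\sigma e^{i\sigma r_*}
\]
as $r\to\infty$, uniformly in $|\arg(\sigma r)-\pi/2|\le\pi$, and it is continued to real $r$ along large circles. It is holomorphic in $\sigma$ on the Riemann surface of the logarithm \cite[Chapter~7]{Ol}. Here we put $\tilde u_-(\sigma)=u_-(e^{i\pi}\sigma)$.

We define $\mathcal Q_\ell$ as the multiset of zeros of
\[
F(\sigma)=W\bigl(u_-(\sigma),u_+(\sigma)\bigr),
\]
with $\sigma\in\C$ in case (dS), and with $-\pi/2<\arg\sigma<3\pi/2$ in case (S). In case (dS), $F(\sigma)=0$ holds exactly when some non-zero solution has the form $|x-x_j|^{\nu_j}\times(\text{analytic})$ at both ends. This says that the field is regular across both future horizons.

The multiset $\mathcal Q_\ell$ is invariant under $\sigma\mapsto-\bar\sigma$. Suppose that $L^2+p>0$ on $(x_-,x_+)$, which holds for all $\ell$ in case (S) and for large $\ell$ in case (dS). Then there are no modes with $\Im\sigma>0$, because $\sigma^2$ would be an eigenvalue of the non-negative operator $-\partial_{r_*}^2+(L^2+p)V$.

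\begin{remark}
The cut-off resolvent has kernel $\pm u_-u_+/F$. Its poles are therefore the zeros of $F$, except at points of $-i\kappa_j\N$ where $u_j$ vanishes identically. In case (S) these points lie on the cut, so the two notions agree.

For $Q=0<\Lambda$ and fixed $M$, they agree for all $\ell\ge1$ unless $\Lambda$ lies in a countable set. Indeed, $u_j$ vanishes at $\sigma=-i\kappa_jn$ exactly when the $n$-th Frobenius obstruction does, and this obstruction is real analytic in $\Lambda$. Rescale $(x_-,x_+)$ to $(-1,1)$ and let $9\Lambda M^2\to1$. Then \eqref{eq:ode} tends to Legendre's equation, and the obstruction tends to a non-zero multiple of $\prod_{m<n}(L^2+p_0+m(m+1))$. Here $p_0$ is the limiting value of $p$, and $L^2+p_0>0$. So the obstruction is not identically zero in $\Lambda$.

For the remaining parameters we make no claim about resolvent poles on the imaginary axis.
\end{remark}

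\subsection{The Twist and the Reflection Formula}
Let $\Sigma$ be the Riemann sphere with the zeros of $V$ removed, and with $\infty$ removed as well if $Q=0$. Fix a base point in $(x_-,x_+)$ and identify solutions with their Cauchy data there. By Lemma~\ref{lem:sing}, analytic continuation defines a representation
\[
\chi\colon\pi_1(\Sigma)\to\mathrm{SL}_2(\C)
\]
that is entire in $\sigma$. Gronwall's inequality for the vector $((1+|\sigma|+L)u,Du)$ gives
\begin{equation}\label{eq:crude}
\|\chi(\gamma)\|\le e^{C_\gamma(1+|\sigma|+L)} .
\end{equation}

For a horizon $x_j$, let $\alpha_j$ be the loop that runs along the real axis towards $x_j$, circles it once counterclockwise, and returns. Put
\[
A_j=\chi(\alpha_j),\qquad\theta_j=\pi\sigma/\kappa_j .
\]
By \eqref{eq:frob}, we have $A_ju_j=e^{\theta_j}u_j$ and $A_j\tilde u_j=e^{-\theta_j}\tilde u_j$, and
\[
w_\pm:=W(u_\pm,\tilde u_\pm)=\mp\frac{2i\kappa_\pm}\pi\sinh\theta_\pm .
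\]
In case (S) we have $w_-=2i\sigma$ instead. Define
\[
\tau(\sigma)=\frac{F(\sigma)F(e^{i\pi}\sigma)}{w_+w_-}.
\]

\begin{prop}\label{prop:reflect}
We have $\tau(\sigma)\ge1$ for $\sigma>0$. For $m,n\in\Z$,
\begin{align}
\tr(A_+^mA_-^n)&=2\cosh(m\theta_++n\theta_-)-4\tau\sinh(m\theta_+)\sinh(n\theta_-)&&\text{in case \emph{(dS)},}\label{eq:refdS}\\
W(A_+^mu_-,\tilde u_-)/w_-&=e^{m\theta_+}-2\tau\sinh(m\theta_+)&&\text{in case \emph{(S)}.}\label{eq:refS}
\end{align}
\end{prop}

\begin{proof}
By continuity we may assume $w_+w_-\ne0$. Let $P_j$ be the projection onto $u_j$ along $\tilde u_j$, so that
\[
P_jv=\frac{W(v,\tilde u_j)}{w_j}u_j,\qquad(I-P_j)v=\frac{W(u_j,v)}{w_j}\tilde u_j .
\]
Then $\tr(P_+(I-P_-))=\tau$. Since $\tr P_j=1$, it follows that
\[
\tr((I-P_+)P_-)=\tau,\qquad\tr(P_+P_-)=\tr((I-P_+)(I-P_-))=1-\tau .
\]
Inserting $A_j^m=e^{m\theta_j}P_j+e^{-m\theta_j}(I-P_j)$ gives \eqref{eq:refdS}. It also gives \eqref{eq:refS}, whose left-hand side is $\tr(A_+^mP_-)$.

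For $\sigma>0$ we have $\tilde u_j=\overline{u_j}$ and $w_+w_->0$. Hence
\[
1-\tau=\tr(P_+P_-)=-\frac{|W(u_-,\tilde u_+)|^2}{w_+w_-}\le0 .\qedhere
\]
\end{proof}

In particular, there are no non-zero real modes.

\section{Growth of the Twist}\label{sec:growth}

We now write $\sigma=Lz$ and let $L\to\infty$. The growth of solutions is governed by the quadratic differential
\[
\varphi_z=\frac{V(x)-z^2}{V(x)^2}\,dx^2 .
\]

\subsection{Estimates along Paths}
Let $\gamma$ be a path in $\C$ that avoids $0$ and the zeros of $V$ and of $V-z^2$. Choose a continuous branch $k$ of $\sqrt{L^2V-\sigma^2}$ along $\gamma$. For a solution $u$ define $Z=(Z_1,Z_2)$ by
\[
u=Z_1+Z_2,\qquad Du=k(Z_1-Z_2).
\]
Along $\gamma$, equation \eqref{eq:ode} becomes
\begin{equation}\label{eq:system}
Z'=\begin{pmatrix}a&0\\0&-a\end{pmatrix}Z+BZ,\qquad a=\frac{k\gamma'}V,\qquad|B_{mn}|\le b:=\frac{|\gamma'|}2\,\frac{|p|+|\partial_xk|}{|k|}.
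\end{equation}
For fixed $z$ and compact $\gamma$ we have $a=L\sqrt{\varphi_z}(\gamma')$ and $b=O(1)$.

We call $u\neq0$ \emph{dominant} for $k$ at a point if $|Z_2|\le|Z_1|/2$ there. Replacing $k$ by $-k$ exchanges $Z_1$ and $Z_2$.

\begin{lemma}\label{lem:cone}
\begin{enumerate}
\item[(i)] Along $\gamma$, the norm $|Z|$ grows by a factor of at most $\exp\int(|\Re a|+2b)$.
\item[(ii)] Suppose $\Re a>3b$ along $\gamma$. A solution that is dominant at the initial point stays dominant, and $|(\log|Z_1|)'-\Re a|\le2b$.
\item[(iii)] We always have $|W(u,v)|\le2|k||Z^u||Z^v|$. If $u$ is dominant for $k$ and $v$ is dominant for $-k$ at the same point, then $|W(u,v)|\ge|k||Z^u||Z^v|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Gronwall's inequality. For (ii), the quotient $\zeta=Z_2/Z_1$ satisfies
\[
\zeta'=-2a\zeta+B_{21}+(B_{22}-B_{11})\zeta-B_{12}\zeta^2 .
\]
On $|\zeta|=1/2$ this gives $(\log|\zeta|)'\le-2\Re a+9b/2<0$, so the disc $|\zeta|\le1/2$ is invariant. Moreover $Z_1'/Z_1=a+B_{11}+B_{12}\zeta$. Part (iii) follows from $W(u,v)=2k(Z_2^uZ_1^v-Z_1^uZ_2^v)$.
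\end{proof}

We call $\gamma$ \emph{transverse} if $\Re\sqrt{\varphi_z}(\gamma')>0$ everywhere, including one-sided derivatives, for some continuous branch of the root. For a \emph{closed transverse curve} we also require that this branch returns to itself. Transversality of a compact path persists under small changes of $z$ and of the path, and it implies $\Re a>3b$ for large $L$.

\begin{lemma}\label{lem:loop}
For every closed curve $\gamma$ as above,
\[
\limsup_{L\to\infty}L^{-1}\log|\tr\chi(\gamma)|\le\int_\gamma|\Re\sqrt{\varphi_z}| .
\]
If $\gamma$ is a closed transverse curve for $z_0$, then, uniformly for $z$ near $z_0$ and large $L$,
\[
\log|\tr\chi(\gamma)|=L\Re\int_\gamma\sqrt{\varphi_z}+O(1).
\]
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:cone}(i). In the second, the monodromy maps the disc $|\zeta|\le1/2$ into itself, so it has a dominant eigenvector. By Lemma~\ref{lem:cone}(ii), the eigenvalue has modulus $\exp(L\Re\int_\gamma\sqrt{\varphi_z}+O(1))$. The other eigenvalue is its reciprocal.
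\end{proof}

\subsection{Regular Frequencies}
Suppose that $z\ne0$ and that $z^2$ is not a critical value of $V$. Then the zeros of $\varphi_z$ are simple. There is a double pole at each simple zero of $V$, and in case (S) a pole of order four at $x=0$. The point $\infty$ is a simple pole if $Q=0$ and an ordinary point if $Q\neq0$.

We refer to the zeros and the simple pole as \emph{vertices}. A \emph{trajectory} is a maximal curve along which $\Re\int\sqrt{\varphi_z}$ is constant. We call $z$ \emph{regular} if, in addition to the above, $\Re z\ne0$ and no trajectory has both ends at vertices.

\begin{lemma}\label{lem:generic}
Almost every $z\in\C$ is regular.
\end{lemma}

\begin{proof}
Let $E_z$ be the compact curve $y^2=V(x)-z^2$, whose branch points are the vertices. A trajectory with both ends at vertices has two lifts to $E_z$. They form a cycle $\beta$ that avoids the poles of $y\,dx/V$ and whose period
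\[
\Pi(z)=\oint_\beta\frac{y\,dx}V
\]
is imaginary and non-zero.

Locally in $z$ there are countably many classes $\beta$, and each period is holomorphic. The real part of a non-constant period vanishes only on a null set. It therefore suffices to show that a constant period is zero.

Differentiating under the integral gives
\[
\Pi-z\Pi'=\oint_\beta\frac{dx}y .
\]
If $\Pi$ is constant, then $\oint_\beta dx/y$ equals the same constant. Continue this integral analytically to $z\to\infty$ along a ray, and substitute $x=z^{2/d}\xi$ with $d=\deg V\in\{3,4\}$. The polynomial $z^{-2}V(z^{2/d}\xi)-1$ converges to one with $d$ simple roots. So the integral is $O(|z|^{2/d-1})$ and tends to zero.
\end{proof}

For regular $z$ we use the following description of the trajectories; see Strebel \cite{Str} and Bridgeland--Smith \cite[\S\S3.3--3.6]{BS}, applied to $-\varphi_z$.
\begin{itemize}
\item Three trajectories leave each zero and one leaves the simple pole. These \emph{separatrices} tend to poles of order at least two.
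\item They cut the sphere into finitely many domains. The function $w=\int\sqrt{\varphi_z}$ maps each domain conformally onto a strip $\{0<\Re w<h\}$ or a half-plane $\{\Re w>0\}$. Each boundary line contains exactly one vertex.
\item There are no half-planes in case (dS). In case (S) there are two, and in them the lines $\Im w=\text{const}$ tend to $r=\infty$ in the directions $\arg r=\pm\pi/2-\arg z$.
\end{itemize}

In each strip, join the two vertices by the segment that is straight in $w$. Give this edge the \emph{weight} $h$. In each half-plane, draw the ray from the vertex on which $\Im w$ is constant; we call it a \emph{leg}.

Sliding along trajectories retracts $\Sigma\cup\{\infty\}$ onto the resulting graph. Zeros have valence three, and the simple pole has valence one. If $Q=0$, we replace the vertex $\infty$ by a small circle around it, of weight zero. We obtain a graph $G$ that is a deformation retract of $\Sigma$.

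\subsection{Traces}
For $\gamma\in\pi_1(\Sigma)$, let $|\gamma|_z$ be the infimum of $\int|\Re\sqrt{\varphi_z}|$ over the closed curves that are freely homotopic to $\gamma$ and avoid $0$, $\infty$ and the zeros of $\varphi_z$.

\begin{prop}\label{prop:trace}
In case \emph{(dS)}, let $z$ be regular. Then for every $\gamma\in\pi_1(\Sigma)$,
\[
\lim_{L\to\infty}L^{-1}\log|\tr\chi(\gamma)|=|\gamma|_z .
\]
This number is the total weight of the cyclically reduced edge path in $G$ that represents $\gamma$.
\end{prop}

\begin{proof}
Any closed edge path of weight $H$ is homotopic to curves with $\int|\Re\sqrt{\varphi_z}|$ arbitrarily close to $H$. Indeed, $\Re w$ is monotone on each edge, and small circles around a vertex have small length for $|\sqrt{\varphi_z}|$. By Lemma~\ref{lem:loop}, the trace along such a path is at most $e^{L(H+o(1))}$.

Now let $H$ be the weight of the cyclically reduced path. It suffices to show that the limit equals $H$. The previous paragraph then gives $|\gamma|_z\le H$, and the first part of Lemma~\ref{lem:loop} gives $H\le|\gamma|_z$. If $H=0$, the trace is $2$ by Lemma~\ref{lem:sing}, so assume $H>0$.

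The path is a cyclic sequence of edges. At a zero it arrives through one of the three sectors between the separatrices and leaves through another. At its $i$-th visit to the simple pole it winds $m_i\ne0$ times and returns along the same edge.

\smallskip
\emph{First case: all $m_i=1$.}
Any two sectors at a zero share a separatrix. Near the zero, one branch of $w$ maps them to the half-discs $\Re w<0$ and $\Re w>0$, and maps their common separatrix into the imaginary axis. Replace the passage through $w=0$ by a broken line through a nearby point of this separatrix. Then $\Re w$ increases strictly along the new path.

At the simple pole, the single sector is adjacent to itself along the separatrix. The same construction applies, and it produces one turn around the pole in whichever direction we choose.

After a small perturbation to avoid $0$ and $\infty$, we obtain a closed transverse curve in the class of $\gamma$ with $\Re\int\sqrt{\varphi_z}=H$. Lemma~\ref{lem:loop} gives the claim.

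\smallskip
\emph{Second case: arbitrary $m_i$.}
The monodromy $A$ around the simple pole satisfies $(A-I)^2=0$. Hence
\[
A^m=mA+(1-m)I\qquad(m\in\Z).
\]
Substitute this at each visit. Then $\tr\chi(\gamma)$ is $\prod_im_i$ times the trace from the first case, plus a fixed linear combination of traces along paths in which at least one winding is omitted. Each of these paths backtracks along the edge that ends at the pole, so it is homotopic to an edge path of weight less than $H$. Their traces are exponentially smaller, and $\prod_im_i\neq0$.
\end{proof}

\section{Counting the Modes}\label{sec:count}

Both theorems will follow from the next proposition.

\begin{prop}\label{prop:main}
\begin{enumerate}
\item[(i)] There are $\delta,L_0>0$ such that $\mathcal Q_\ell$ has no point with $|\sigma|\le\delta L$ if $L\ge L_0$.
\item[(ii)] We have $n_\ell(R)\le CR$ for all $\ell$ and all $R\ge1$.
\item[(iii)] The measures $\mu_\ell$ converge vaguely to a measure $\mu\ne0$ that does not depend on the field.
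\end{enumerate}
\end{prop}

We will use the folding map $\Phi(z)=\Re z-i|\Im z|$, which is continuous and proper.

\subsection{The de Sitter Case}
Define
\[
T(\sigma)=4\tau\sinh\theta_+\sinh\theta_-=\frac{\pi^2}{\kappa_+\kappa_-}F(\sigma)F(-\sigma).
\]
This function is entire and even, and its zeros are $\mathcal Q_\ell\cup(-\mathcal Q_\ell)$. By \eqref{eq:refdS} and \eqref{eq:crude},
\begin{equation}\label{eq:TdS}
T=2\cosh(\theta_++\theta_-)-\tr(A_+A_-),\qquad|T|\le e^{C(1+|\sigma|+L)} .
\end{equation}

\begin{lemma}\label{lem:lowdS}
There are $\delta,L_0>0$ such that $|T(\sigma)|\ge1$ for $|\sigma|\le\delta L$ and $L\ge L_0$.
\end{lemma}

\begin{proof}
Write $V=(x-x_-)(x_+-x)g(x)$, so that $g>0$ on $[x_-,x_+]$. Consider the thin ellipse
\[
x=\frac{x_++x_-}2-\frac{x_+-x_-}2\cos(t+i\varepsilon),\qquad0\le t\le2\pi .
\]
On it, $\sqrt{\varphi_0}=dt/\sqrt g$. So for small $\varepsilon>0$ it is a closed transverse curve for $z=0$. Up to orientation it is freely homotopic to $\alpha_+\alpha_-$.

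By Lemma~\ref{lem:loop} there is $c_0>0$ with $|\tr(A_+A_-)|\ge e^{c_0L}$ for small $|z|$ and large $L$. The other term in \eqref{eq:TdS} is at most $2e^{C|z|L}$.
\end{proof}

\begin{lemma}\label{lem:limitdS}
Let $z$ be regular, and put $h_\pm=\pi|\Re z|/\kappa_\pm$. Then $L^{-1}\log|T(Lz)|$ converges as $L\to\infty$ to
\begin{equation}\label{eq:UdS}
U(z)=|\alpha_+^n\alpha_-^{-n}|_z-(n-1)(h_++h_-),
\end{equation}
where $n$ is any sufficiently large integer.
\end{lemma}

\begin{proof}
Since $\tr A_\pm=2\cosh\theta_\pm$, Proposition~\ref{prop:trace} gives $|\alpha_\pm|_z=h_\pm>0$.

Write $\alpha_\pm$ as conjugates of cyclically reduced edge paths $\beta_\pm$ in $G$. Then $\alpha_+^n\alpha_-^{-n}$ is represented by the cyclic word $\beta_+^n\,g\,\beta_-^{-n}g^{-1}$, with a fixed edge path $g$. The number of edges cancelled in reducing this word is bounded independently of $n$. Otherwise two infinite periodic words would coincide, and a non-trivial power of $\alpha_+$ would equal a power of $\alpha_-$. This is impossible, since $\alpha_+$ and $\alpha_-$ belong to a free basis of $\pi_1(\Sigma)$.

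Consequently $|\alpha_+^n\alpha_-^{-n}|_z\ge n(h_++h_-)-C_z$, and for large $n$,
\begin{equation}\label{eq:strict}
|\alpha_+^n\alpha_-^{-n}|_z>n|h_+-h_-| .
\end{equation}
Fix such an $n$. By \eqref{eq:refdS},
\[
T=\bigl[\tr(A_+^nA_-^{-n})-2\cosh n(\theta_+-\theta_-)\bigr]\,\frac{\sinh\theta_+\sinh\theta_-}{\sinh n\theta_+\sinh n\theta_-}.
\]
By Proposition~\ref{prop:trace} and \eqref{eq:strict}, the trace is exponentially larger than the other term in the bracket. The quotient has modulus $\exp(-L(n-1)(h_++h_-)+o(L))$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main} in case \emph{(dS)}]
Part (i) follows from Lemma~\ref{lem:lowdS}.

Let $L\ge L_0$. By \eqref{eq:TdS}, Lemma~\ref{lem:lowdS} and Jensen's formula, $n_\ell(R)\le C(1+R+L)$. Together with (i) this gives (ii). For each of the finitely many remaining $\ell$, the function $T$ is of exponential type, and it is not identically zero because $\tau\ge1$ on $(0,\infty)$. So (ii) holds for these as well.

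By \eqref{eq:TdS} and Lemmas~\ref{lem:generic} and \ref{lem:limitdS}, we may apply Lemma~\ref{lem:sub} to $T(Lz)$ on $\C$. For large $\ell$, the zeros of $T$ are the modes, which lie in the lower half-plane, and their complex conjugates. Therefore
\begin{equation}\label{eq:mudS}
\mu_\ell\longrightarrow\mu=\tfrac1{4\pi}\Phi_*(\Delta U).
\end{equation}
The function $U$ depends only on $V$, so $\mu$ does not depend on the field.

Suppose that $\mu=0$. Then $U$ is harmonic and even, and $U\le C(1+|z|)$, so $U$ is constant. But $\tau\ge1$ gives
\[
U(z)\ge\limsup L^{-1}\log|T(Lz)|\ge\pi(\kappa_+^{-1}+\kappa_-^{-1})z\qquad\text{for all }z>0,
\]
which is a contradiction.
\end{proof}

\subsection{The Schwarzschild Case}
By scaling we may take $2M=1$. Then $\theta_+=2\pi\sigma$, $r_*=r+\log(r-1)$, and
\[
\varphi_z=\Bigl(\frac1{r(r-1)}-\frac{z^2r^2}{(r-1)^2}\Bigr)dr^2 .
\]
We work in the variable $r$ and put $\vartheta=\pi/2-\arg\sigma$. Define
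\begin{equation}\label{eq:TS}
T(\sigma)=2\tau\sinh\theta_+=\frac\pi\sigma F(\sigma)F(e^{i\pi}\sigma)=e^{\theta_+}-\frac{W(A_+u_-,\tilde u_-)}{2i\sigma}.
\end{equation}
The zeros of $T$ in $\Re\sigma>0$ are the modes with positive real part and their complex conjugates.

\begin{lemma}\label{lem:upS}
For each $\varepsilon>0$ there is $C$ such that $|T(\sigma)|\le e^{C|\sigma|}$ whenever $|\arg\sigma|\le3\pi/4$ and $|\sigma|\ge\varepsilon(1+L)$.
\end{lemma}

\begin{proof}
On the ray $r=te^{i\vartheta}$, $t\ge4$, the function $\Im(\sigma r_*)$ is increasing and
\[
\int|(L^2+p)V|\,|dr_*|\le C(1+L^2).
\]
The Volterra equation for $e^{-i\sigma r_*}u_-$ on this ray has the kernel
\[
\frac{e^{2i\sigma(r_*'-r_*)}-1}{2i\sigma},
\]
which is bounded by $1/|\sigma|$. Gronwall's inequality gives
\[
|u_-|+|\sigma|^{-1}|Du_-|\le C|e^{i\sigma r_*}|\,e^{C(1+L^2)/|\sigma|}.
\]
So the Cauchy data of $u_-$ at $4e^{i\vartheta}$ are at most $e^{C|\sigma|}$. We carry them to the base point along a path of bounded length, as in \eqref{eq:crude}. The same argument applies to $\tilde u_-$, and \eqref{eq:TS} gives the bound.
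\end{proof}

The next lemma keeps the modes away from the branch point and from the cut.

\begin{lemma}\label{lem:cut}
Every $z_0\in-i[0,\infty)$ has a neighbourhood that contains no point of $L^{-1}\mathcal Q_\ell$ for large $\ell$.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider $-\pi/2<\arg\sigma<0$, so that $\pi/2<\vartheta<\pi$. If such a $\sigma$ is a mode, then $u_-$ is a multiple of $u_+\ne0$, and hence $W(A_+^{\pm1}u_-,u_-)=0$. We show that one of these two Wronskians does not vanish.

\smallskip
\emph{The ray.}
Traverse the ray $r=te^{i\vartheta}$, $t\ge4$, inwards at unit speed. Choose the branch
\[
k=e^{-i\vartheta}\sqrt{|\sigma|^2+L^2t^{-2}(1-1/r)},
\]
with the principal root. In \eqref{eq:system} we then have $a=ke^{i\vartheta}r/(r-1)$, so
\[
\Re a\ge\frac{L}{Ct},\qquad b\le\frac Ct,
\]
uniformly in $\sigma$ and $L\ge1$. As $t\to\infty$, both $k$ and $Du_-/u_-$ tend to $-i\sigma$, so $Z_2/Z_1\to0$. By Lemma~\ref{lem:cone}(ii), $u_-$ is dominant for $k$ at $4e^{i\vartheta}$ once $L$ is large.

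Suppose now that we have a transverse path from $4e^{i\vartheta}$ to itself with two properties. Its branch starts as $k$ and ends as $-k$. And it represents $\alpha_+^{\pm1}$, the base points being joined through the upper half-plane. Then $A_+^{\pm1}u_-$ is dominant for $-k$ at $4e^{i\vartheta}$ for large $L$. Lemma~\ref{lem:cone}(iii) gives $W(A_+^{\pm1}u_-,u_-)\neq0$.

These conditions are stable under small changes of $z$ and $\vartheta$. It therefore suffices to find such paths for $z=0$ and every $\vartheta\in[\pi/2,\pi]$, and for $z=-i\eta$ with $\eta>0$ and $\vartheta=\pi$.

\smallskip
\emph{The branch point.}
Put $r=(1+\cosh w)/2$, so that $\varphi_0=dw^2$. The point $4e^{i\vartheta}$ corresponds to some $w_0$ with $\Re w_0>0$ and $0<\Im w_0\le\pi$, and $\Re w$ decreases along the inward ray. For small $\varepsilon>0$, take the polygon with vertices
\[
w_0,\quad\varepsilon,\quad i\varepsilon,\quad-\varepsilon,\quad-w_0 .
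\]
Along it $\Re w$ decreases strictly. Its image approaches $r=1$ through the upper half-plane, circles it once, and returns the same way with the opposite branch.

\smallskip
\emph{The cut.}
Let $z=-i\eta$. Then
\[
\varphi_z=\Bigl(\frac{\eta^2r^2}{(r-1)^2}+\frac1{r(r-1)}\Bigr)dr^2=\frac{\eta^2r^3+r-1}{r(r-1)^2}\,dr^2 .
\]
There is one zero $r_1\in(0,1)$, and the other two zeros have real part $-r_1/2$. The negative real axis is transverse.

So is the ray $\arg r=\pi/3$. To see this, let $\psi=\arg(r-1)\in(\pi/3,\pi)$. Evaluated on the tangent vector, the two terms of $\varphi_z$ have arguments $4\pi/3-2\psi$ and $\pi/3-\psi$. Both lie in $(-2\pi/3,2\pi/3)$, and they differ by less than $\pi$. Their sum therefore avoids $(-\infty,0]$.

On the sector $0<\arg r<\pi/3$ take the branch $w=\int_0^r\sqrt{\varphi_z}$ with $w\sim-2i\sqrt r$ at $0$. It has no critical points in the sector. Continuing above $r_1$ and above $1$, we find the following behaviour of $\Re w$.
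\begin{itemize}
\item It increases from $0$ to $\infty$ along the ray $\arg r=\pi/3$.
\item It vanishes on $[0,r_1]$ and is negative on $(r_1,1)$.
\item It increases from $-\infty$ to $\infty$ along $(1,\infty)$.
\item Within the sector it tends to $-\infty$ at $r=1$ and to $+\infty$ at infinity.
\end{itemize}
Each positive level set in the closed sector is thus a compact one-dimensional manifold with exactly two boundary points. So it contains an arc from the ray to $(1,\infty)$.

For small $\varepsilon>0$, the trajectory through $-\varepsilon$ passes above $0$ and meets the ray. It then reaches $(1,\infty)$, and by reflection in the real axis it closes up around $[0,1]$.

We now build the path from four pieces.
\begin{enumerate}
\item Go along the real axis from $-4$ to $-2\varepsilon$.
\item Spiral once clockwise to $-\varepsilon$, crossing the closed trajectories monotonically.
\item Turn once counterclockwise around the simple pole $r=0$, as in the proof of Proposition~\ref{prop:trace}.
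\item Return along the real axis to $-4$.
\end{enumerate}
This path is transverse and ends with the opposite branch. The passages below $r=0$ in the second and third pieces cancel. What remains is a clockwise loop around $r=1$, reached through the upper half-plane.
\end{proof}

It remains to find the growth rate of $T$. Let $z$ be regular with $\Re z>0$. Fix points $q$ and $\tilde q$ far out on the legs of $G$ with directions $\vartheta$ and $\vartheta-\pi$, respectively.

Let $\gamma_n$ be the path that goes from $q$ to the base point as in the definition of $u_-$, follows $\alpha_+^{-n}$, and then goes to $\tilde q$ as in the definition of $\tilde u_-$. Let $|\gamma_n|_z$ be the infimum of $\int|\Re\sqrt{\varphi_z}|$ over its homotopy class with fixed endpoints.

\begin{lemma}\label{lem:limitS}
For regular $z$ with $\Re z>0$, the quantity $L^{-1}\log|T(Lz)|$ converges as $L\to\infty$ to
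\begin{equation}\label{eq:US}
U(z)=|\gamma_n|_z-|\gamma_0|_z-2\pi(n-1)\Re z,
\end{equation}
where $n$ is any sufficiently large integer.
\end{lemma}

\begin{proof}
Parametrize the first leg inwards by $w$. Beyond $q$ we have $a=L$ and $b=O(1)$, and $Z_2/Z_1\to0$ at infinity for the solution $u_-$. So $u_-$ is dominant at $q$ for the inward branch when $L$ is large. The same holds for $\tilde u_-$ at $\tilde q$.

For a path $\gamma$ from $q$ to $\tilde q$, let $W_\gamma$ be the Wronskian of $\tilde u_-$ with the continuation of $u_-$ along $\gamma$, divided by $|Z^{u_-}(q)|\,|Z^{\tilde u_-}(\tilde q)|$. By Lemma~\ref{lem:cone}(i) and (iii),
\[
\limsup L^{-1}\log|W_\gamma|\le\int_\gamma|\Re\sqrt{\varphi_z}| .
\]
Suppose that $\gamma$ is transverse, starts inwards along the first leg, and ends outwards along the second. Then Lemma~\ref{lem:cone}(ii) and (iii) show that $L^{-1}\log|W_\gamma|$ converges to this integral.

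These two statements replace Lemma~\ref{lem:loop} in the proof of Proposition~\ref{prop:trace}. The reduced edge path from $q$ to $\tilde q$ starts inwards and ends outwards, and we weight its two pieces of legs by the variation of $\Re w$. It is made transverse at the vertices in the same way. Multiple windings around the simple pole are removed in the same way too, since $W_\gamma$ is linear in each factor $A^{m_i}$. Hence
\[
L^{-1}\log|W_{\gamma_n}|\longrightarrow|\gamma_n|_z\qquad\text{for every }n .
\]

By \eqref{eq:refS},
\[
\frac{W_{\gamma_n}}{W_{\gamma_0}}=e^{-n\theta_+}+T\,\frac{\sinh n\theta_+}{\sinh\theta_+}.
\]
The left-hand side has growth rate $|\gamma_n|_z-|\gamma_0|_z\ge-|\gamma_0|_z$. If $2\pi n\Re z>|\gamma_0|_z$, the term $e^{-n\theta_+}$ is exponentially smaller, and \eqref{eq:US} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main} in case \emph{(S)}]
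Part (i) is Lemma~\ref{lem:cut} with $z_0=0$.

For (ii), let $\rho\ge1$, and assume $\rho\ge\delta L$ if $L\ge L_0$. We apply \eqref{eq:jensen} to $\zeta\mapsto T(\rho\zeta)$ on the domain
\[
\{1/2<|\zeta|<4,\ |\arg\zeta|<3\pi/4\}.
\]
By Lemma~\ref{lem:upS} and the bound $T(\rho)\ge2\sinh2\pi\rho$, there are at most $C\rho$ modes with $\rho\le|\sigma|\le2\rho$. Summing over dyadic $\rho$ and using (i) gives (ii).

By Lemmas~\ref{lem:generic}, \ref{lem:upS} and \ref{lem:limitS}, we may apply Lemma~\ref{lem:sub} to $T(Lz)$ on $\{\Re z>0\}$. By Lemma~\ref{lem:cut}, no mass accumulates on the imaginary axis. Hence $\mu_\ell$ converges vaguely on $\C$. The limit $\mu$ is invariant under $z\mapsto-\bar z$, gives no mass to $i\R$, and satisfies
\begin{equation}\label{eq:muS}
\mu=\tfrac1{4\pi}\Phi_*(\Delta U)\qquad\text{on }\{\Re z>0\}.
\end{equation}
Again $\mu$ does not depend on the field.

If $\mu$ were zero, the summation in Section~\ref{sec:sum} would give $N(R)=o(R^3)$. This contradicts the theorem of Hitrik and Zworski \cite{HZ} that $N(R)\ge c_1R^3$ for the scalar field, with some $c_1>0$ and all large $R$.
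\end{proof}

\subsection{Summing over Angular Momenta}\label{sec:sum}

\begin{proof}[Proof of Theorems~\ref{thm:weyl} and~\ref{thm:measure}]
The convergence of $\mu_\ell$ and the vanishing of $\mu$ near $0$ are contained in Proposition~\ref{prop:main}. For $t>0$ put $\ell=\lfloor tR\rfloor$ and
\[
g_R(t)=\frac{(2\ell+1)\,n_\ell(R)}{R^2},\qquad\text{so that}\qquad\frac{N(R)}{R^3}=\int_0^\infty g_R(t)\,dt .
\]
Here $n_\ell=0$ if $\ell$ is less than the spin. By Proposition~\ref{prop:main}(i) and (ii), the functions $g_R$ are uniformly bounded and supported in a fixed interval.

Fix $t>0$. As $R\to\infty$ we have $L/R\to t$, and eventually
\[
n_\ell(R)=L\,\mu_\ell(\{|z|\le R/L\}).
\]
For all but countably many $t$, the circle $|z|=1/t$ has $\mu$-measure zero. For these $t$,
\[
g_R(t)\longrightarrow2t^2\,\mu(\{|z|\le1/t\}).
\]
Dominated convergence and Fubini's theorem give
\[
\lim_{R\to\infty}\frac{N(R)}{R^3}=\int_0^\infty2t^2\,\mu(\{|z|\le1/t\})\,dt=\frac23\int_\C|z|^{-3}\,d\mu(z).
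\]
The limit is finite by the uniform bound on $g_R$. It is positive because $\mu\ne0$.
\end{proof}

\begin{remark}
In case (dS), Jensen's formula and \eqref{eq:mudS} express the constant directly through the function \eqref{eq:UdS}:
\[
c=3\int_0^\infty\Bigl(\frac1{2\pi}\int_0^{2\pi}U(\rho e^{i\theta})\,d\theta-U(0)\Bigr)\frac{d\rho}{\rho^4},\qquad U(0)=2\int_{x_-}^{x_+}\frac{dx}{\sqrt{V(x)}} .
\]
The value of $U(0)$ comes from the ellipse in the proof of Lemma~\ref{lem:lowdS}.
\end{remark}

\end{document}
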